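\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\IN}{IN}
\DeclareMathOperator{\BC}{BC}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{$h$-vectors of matroids by deletion and contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof that the matroid complex and the broken circuit
complex of a matroid have log-concave $h$-vectors with no internal zeros.
This was proved by Huh for matroids representable in characteristic zero, and
by Ardila, Denham, and Huh in general. We write down a quadratic form whose
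coefficients are built from beta invariants, and show by deletion and
contraction that it has at most one positive eigenvalue. The argument applies
to every matroid. It uses no algebraic geometry, Hodge theory, or Lorentzian
polynomials.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $(a_i)$ be a sequence of nonnegative numbers. It is \emph{log-concave} if
\[
a_{i-1}a_{i+1}\le a_i^2
\]
for any three consecutive terms, and it has \emph{no internal zeros} if its
nonzero terms are consecutive. Log-concavity says that certain symmetric
$2\times2$ matrices have at most one positive eigenvalue. Such a statement may
become accessible to induction once the matrix is placed inside a larger one.
Our aim is to do this for the $h$-vectors of a matroid.

Let $M$ be a matroid of rank $r$ on a finite ordered set $E$; we follow the
terminology of \cite{Oxley}. A \emph{broken circuit} is a circuit with its
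smallest element removed. Two simplicial complexes are attached to $M$:
\begin{enumerate}
\item the \emph{matroid complex} $\IN(M)$, whose faces are the independent sets;
\item the \emph{broken circuit complex} $\BC(M)$, whose faces are the sets
containing no broken circuit.
\end{enumerate}
For either complex, let $f_i$ count the faces with $i$ elements. The sequence
$(f_i)$ is the \emph{$f$-vector}, and the \emph{$h$-vector} $(h_i)$ is given by
\[
\sum_{i=0}^r h_i\,q^{r-i}=\sum_{i=0}^r f_i\,(q-1)^{r-i}.
\]

\begin{theorem}\label{main}
For every matroid $M$, the $h$-vectors of $\IN(M)$ and of $\BC(M)$ are
log-concave sequences of nonnegative integers with no internal zeros.
\end{theorem}

Huh proved this for matroids representable over a field of characteristic zero
\cite{Huh}. He combined a formula of Denham, Garrousian, and Schulze for the
variety of critical points of an arrangement \cite{DGS} with the log-concavity
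of the multidegrees of a subvariety of $\mathbb P^m\times\mathbb P^n$. Ardila,
Denham, and Huh removed the hypothesis by establishing the Hodge--Riemann
relations for the conormal fan \cite{ADH}. Further proofs were given by Berget,
Spink, and Tseng for $\IN(M)$ \cite{BST}, and by Berget, Eur, Spink, and Tseng
for both complexes \cite{BEST}. These too depend on Hodge--Riemann relations of
the kind introduced in \cite{AHK}.

The proof below uses the deletion--contraction recurrence, Whitney's broken
circuit theorem, and Sylvester's law of inertia. It is an induction on $|E|$
whose base case is the empty matroid.

As noted in \cite{Huh}, Theorem \ref{main} and \cite[Lemma 5.1]{Lenz} give the
following.

\begin{corollary}\label{fvector}
If $M$ is loopless, the $f$-vectors of $\IN(M)$ and of $\BC(M)$ satisfy
$f_{i-1}f_{i+1}<f_i^2$ for $0<i<r$.
\end{corollary}

For $f$-vectors, proofs of log-concavity without Hodge theory are already known.
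See \cite{ALOV,BH} for $\IN(M)$, \cite{BL} for $\BC(M)$, and \cite{ZD} for
broken circuit complexes of graphs. Each of them shows by induction that certain
quadratic forms have at most one positive eigenvalue, and we adopt that
strategy. Log-concavity of an $f$-vector does not, however, imply that of the
$h$-vector.

\begin{remark}
Several ingredients come from earlier work. Our form is modeled on the
intersection form on the conormal fan \cite{ADH}. Its products of beta
invariants are, up to sign, the weights of the Chern--Schwartz--MacPherson
cycles of L\'opez de Medrano, Rinc\'on, and Shaw \cite{LRS}. Lemma \ref{dc}
adapts their deletion--contraction formula, and its negative squares imitate the
semi-small decomposition of \cite{BHMPW} in degree one. Lemma \ref{linear}(1) is
a recursive version of the formula for the degrees of those cycles
\cite{LRS,ADH}. Lemma \ref{sum} is a variant of the criterion in \cite{ALOV} for
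a sum of two polynomials to be log-concave. All of these lemmas are proved
here. What appears to be new is the induction of Section \ref{induction}, which
obtains the signature for $M$ directly from the signatures for $M\setminus e$
and $M/e$.
\end{remark}

We recall two applications to graphs, both due to Huh \cite{Huh}.

\subsection{Reliability polynomials}

Keep each edge of a connected graph on $n$ vertices independently with
probability $s$. The resulting graph is connected with probability
$s^{n-1}\sum_i h_i(1-s)^i$, where $(h_i)$ is the $h$-vector of the matroid
complex of the cocycle matroid. By Theorem \ref{main}, this sequence is
log-concave, as Colbourn conjectured \cite{Colbourn}.

\subsection{Chromatic polynomials}

Up to sign, the nonzero coefficients of the chromatic polynomial of a loopless
graph form the $f$-vector of the broken circuit complex of its cycle matroid
\cite{Whitney}. By Corollary \ref{fvector}, their absolute values are strictly
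log-concave, as Hoggar conjectured \cite{Hoggar}.

\section{Proof of Theorem \ref{main}}

We write $S+e$ for $S\cup\{e\}$, and $[P]$ for $1$ or $0$ according as the
statement $P$ is true or false. Laurent polynomials in $q$ are compared
coefficientwise. The proof concerns the specialization $T_M(q,0)$ of the Tutte
polynomial,
\[
p(M)=\sum_{S\subseteq E}(-1)^{|S|-\rk S}(q-1)^{r-\rk S}.
\]
It equals $1$ for the empty matroid. Pairing $S$ with $S+e$ gives the familiar
recurrence
\begin{equation}\label{tutte}
p(M)=\begin{cases}
0&\text{if $e$ is a loop},\\
q\,p(M/e)&\text{if $e$ is a coloop},\\
p(M\setminus e)+p(M/e)&\text{otherwise}.
\end{cases}
\end{equation}
By induction, $p(M)$ has nonnegative integer coefficients, and its constant term
is zero unless $E$ is empty.

\subsection{Reduction to the polynomial $p(M)$}

Whitney's theorem (\cite{Whitney}; see \cite[Theorem 3.3]{Brylawski} for
matroids) states that
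\[
\sum_{S\subseteq E}(-1)^{|S|}q^{r-\rk S}=\sum_i(-1)^if_i(\BC(M))\,q^{r-i}.
\]
Replacing $q$ by $1-q$, we get $p(M)=\sum_i h_i(\BC(M))\,q^{r-i}$.

For $\IN(M)$ we follow Brylawski \cite{Brylawski}. The free coextension
$\widehat M$ of $M$ is the matroid on $E+o$ in which, for $S\subseteq E$, the
set $S$ has rank $\min(|S|,\rk S+1)$ and the set $S+o$ has rank $\rk S+1$. In
$p(\widehat M)$, the terms of $S$ and $S+o$ cancel if $S$ is dependent in $M$,
and otherwise add up to $q(q-1)^{r-|S|}$. Hence
$p(\widehat M)=q\sum_i h_i(\IN(M))\,q^{r-i}$.

It therefore suffices to show, for every matroid $M$, that the coefficients of
$p(M)$ are log-concave with no internal zeros.

\subsection{Reduction to one inequality}

Call a linear map $\phi\colon\R[q,q^{-1}]\to\R$ \emph{admissible} if the numbers
$\phi(q^j)$, $j\in\mathbb Z$, are positive and form a log-concave sequence. In
that case $g\mapsto\phi(qg)$ is admissible as well. We will prove that, for
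every admissible $\phi$,
\begin{equation}\label{goal}
\phi\big(p(M)\big)\,\phi\big(q^{-2}p(M)\big)\le\phi\big(q^{-1}p(M)\big)^2.
\end{equation}

This is enough. Write $p(M)=\sum_j t_jq^j$, and fix integers $a\le b$. For
$0<\varepsilon<1$, the map given by
$\phi(q^j)=\varepsilon^{\max(a-j,\,0,\,j-b)}$ is admissible, because the
exponent is convex in $j$. Letting $\varepsilon\to0$ in \eqref{goal} gives
\[
(t_a+\dots+t_b)(t_{a+2}+\dots+t_{b+2})\le(t_{a+1}+\dots+t_{b+1})^2.
\]
The case $a=b$ is log-concavity. The general case shows that
$t_{a+1},\dots,t_{b+1}$ cannot all vanish when $t_a$ and $t_{b+2}$ are nonzero,
so there are no internal zeros.

\subsection{The quadratic form}

For a matroid $K$, let $\beta(K)$ and $\gamma(K)$ be the coefficients of $q$ and
$q^2$ in $p(K)$. The first is Crapo's beta invariant. Both vanish on the empty
matroid. For $F\subseteq G\subseteq E$, put
\[
\beta(F)=\beta(M|F),\qquad \gamma(F)=\gamma(M|F),\qquad
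\beta(F,G)=\beta\big((M|G)/F\big).
\]
Let $V_E$ be the real vector space of pairs $v=(\tau,x)$, where
$\tau\in\R+\R q^{-1}$ and $x=(x_F)_{F\subseteq E}$ is a family of real numbers
with $x_\varnothing=0$. We abbreviate $x_{\{e\}}$ to $x_e$. Define
\[
L_M(x)=\sum_F\beta(F)\,p(M/F)\,x_F
\]
and
\begin{align*}
Q_M(v)=\tau^2p(M)+2\tau L_M(x)
&+\sum_F\big(q^{-1}\beta(F)-\gamma(F)\big)\,p(M/F)\,x_F^2\\
&+\sum_{F\subseteq G}\beta(F)\,\beta(F,G)\,p(M/G)\,\big(2x_Fx_G-x_F^2\big).
\end{align*}
The sums run over all subsets of $E$, but only flats contribute to $L_M$, since
$M/F$ has a loop when $F$ is not a flat. If $M$ itself has a loop, then every
term has a vanishing factor, so $L_M=0$ and $Q_M=0$.

Thus $Q_M$ is a quadratic form on $V_E$ with values in $\R[q,q^{-1}]$. We write
$Q_M(u,v)$ for the symmetric bilinear form with $Q_M(v,v)=Q_M(v)$. The
\emph{index} of a real quadratic form is its number of positive eigenvalues,
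that is, the largest dimension of a subspace on which it is positive definite.

\begin{proposition}\label{index}
For every matroid $M$ and every admissible $\phi$, the real quadratic form
$\phi\circ Q_M$ has index at most one.
\end{proposition}

On the plane $x=0$, the form $\phi\circ Q_M$ has the matrix
\[
\begin{pmatrix}
\phi(p(M))&\phi(q^{-1}p(M))\\
\phi(q^{-1}p(M))&\phi(q^{-2}p(M))
\end{pmatrix}.
\]
Its entries are nonnegative, so it would be positive definite if \eqref{goal}
failed. Hence Proposition \ref{index} implies Theorem \ref{main}.

\subsection{Deletion and contraction}

Let $e\in E$ be an element that is not a loop. For $v=(\tau,x)\in V_E$, define
$v'=(\tau,x')\in V_{E\setminus e}$ by
\[
x'_S=\begin{cases}x_{S+e}&\text{if }e\in\cl(S),\\
x_S&\text{if }e\notin\cl(S).\end{cases}
\]
Let $R$ be the form on $V_{E\setminus e}$ equal to $q\,Q_{M/e}$ if $e$ is a
coloop, and to $Q_{M\setminus e}+Q_{M/e}$ otherwise.

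\begin{lemma}\label{dc}
If $x_e=0$, then
\begin{equation}\label{Qdc}
Q_M(v)=R(v')-\sum_{S:\ e\notin\cl(S)}
\beta(S)\,p\big(M/(S+e)\big)\,(x_{S+e}-x_S)^2.
\end{equation}
Moreover, $L_M(x)$ equals $q\,L_{M/e}(x')$ if $e$ is a coloop, and
$L_{M\setminus e}(x')+L_{M/e}(x')$ otherwise.
\end{lemma}

\begin{proof}
Each term of $Q_M$ belongs to a chain
$\varnothing=F_0\subseteq\dots\subseteq F_m=E$ with $m\le3$. Its coefficient has
one factor for each minor $(M|F_j)/F_{j-1}$: the last minor contributes $p$, and
the others contribute $\beta$ or $\gamma$. Such a chain is specified by a chain
$\varnothing=S_0\subseteq\dots\subseteq S_m=E\setminus e$ together with the
position $i\in\{1,\dots,m\}$ at which $e$ enters, so that $F_j=S_j$ for $j<i$
and $F_j=S_j+e$ for $j\ge i$. Let $K$ be the $i$-th minor, the one containing
$e$. Let $k\ge1$ be the least index with $e\in\cl(S_k)$; if $e$ is a coloop of
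$M$, put $k=m$. We sort the terms into three groups.

\smallskip
\emph{Terms with $i>k$.} Here $e$ is a loop of $K$, and the term vanishes.

\smallskip
\emph{Terms with $i=k$.} Here $x_{F_j}=x'_{S_j}$ for $0<j<m$. Compare our minors
with those that the chain $(S_j)$ determines in $M\setminus e$ and in $M/e$. In
position $k$, the latter are $K\setminus e$ and $K/e$. In any other position the
three minors coincide, because $e\notin\cl(S_j)$ for $j<k$, and
$e\in\cl(S_{j-1})$ for $j>k$. The element $e$ is not a loop of $K$. It is a
coloop of $K$ only when it is a coloop of $M$, and then $K$ is the last minor.
Applying \eqref{tutte} to $K$, we see that these terms add up to $R(v')$.

\smallskip
\emph{Terms with $i<k$.} Here $e$ is a coloop of $K$, and $K$ is not the last
minor. Since $p(K)=q\,p(K\setminus e)$, we have
$\gamma(K)=\beta(K\setminus e)$. Also $\beta(K)=1$ if $e$ is the only element of
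$K$, and $\beta(K)=0$ otherwise. The terms with $F=\{e\}$ vanish because
$x_e=0$. So for each $S$ with $e\notin\cl(S)$, just two terms remain: the one
containing $\gamma(S+e)=\beta(S)$, and the one containing $\beta(S,S+e)=1$.
Their sum is
\[
\beta(S)\,p\big(M/(S+e)\big)\,\big(-x_{S+e}^2+2x_Sx_{S+e}-x_S^2\big).
\]

This proves \eqref{Qdc}. The formula for $L_M$ is its part linear in $\tau$.
\end{proof}

\subsection{Two facts about $L_M$}

For an element $e$ that is not a loop of $M$, define
\[
z_S=[\,e\in\cl_M(S)\,]\quad(S\subseteq E\setminus e),\qquad
\Delta(M,e)=q^{-1}p(M\setminus e)-L_{M\setminus e}(z).
\]

\begin{lemma}\label{linear}
\leavevmode
\begin{enumerate}
\item For every $i\in E$, we have $\sum_{F\ni i}\beta(F)\,p(M/F)=q^{-1}p(M)$.
\item We have $\Delta(M,e)\ge0$, and $\Delta(M,e)\ne0$ if $M/e$ is loopless.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by induction on $|E|$. If $M$ has a loop, then both sides
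of (1) vanish and $\Delta(M,e)=0$. So let $M$ be loopless.

(1) If $E=\{i\}$, both sides are $1$. Otherwise choose $e\ne i$. The left side
is $L_M(x)$ for $x_F=[i\in F]$, and we have $x_e=0$ and $x'_S=[i\in S]$. By
Lemma \ref{dc} and \eqref{tutte}, the two sides obey the same recurrence.

(2) Put $N=M\setminus e$. If $e$ is parallel to another element $i$, then
$z_S=[i\in S]$ for all flats $S$ of $N$, and $\Delta(M,e)=0$ by (1). If
$E=\{e\}$, then $\Delta(M,e)=q^{-1}$.

In the remaining case $M/e$ is loopless and there is an element $f\ne e$. Then
$z_f=0$, so Lemma \ref{dc} applies to $N$, $f$, and $z$. The resulting family is
$z'_S=[e\in\cl_M(S)]$, which is the family attached to $(M\setminus f,e)$.
Entry by entry, it is at most the family $[e\in\cl_M(S+f)]$ attached to
$(M/f,e)$; note that $e$ is not a loop of $M/f$. Since $L_{N/f}$ has nonnegative
coefficients, we obtain
\begin{align*}
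\Delta(M,e)&=q\,\Delta(M\setminus f,e)
&&\text{if $f$ is a coloop of $N$ (so that $N/f=N\setminus f$)},\\
\Delta(M,e)&\ge\Delta(M\setminus f,e)+\Delta(M/f,e)&&\text{otherwise}.
\end{align*}
By induction, the terms on the right are nonnegative, and
$\Delta(M\setminus f,e)\ne0$ because $(M\setminus f)/e$ is loopless.
\end{proof}

The first part produces vectors in the kernel of $Q_M$.

\begin{lemma}\label{kernel}
For $e\in E$, let $\kappa=(q^{-1},y)\in V_E$, where $y_F=-[e\in F]$. Then
$Q_M(\kappa,v)=0$ for all $v\in V_E$.
\end{lemma}

\begin{proof}
Expand $Q_M(\kappa,v)$ for $v=(\tau,x)$. The coefficient of $\tau$ is
$q^{-1}p(M)+L_M(y)$, which is zero by Lemma \ref{linear}(1). The coefficient of
$x_F$ is
\begin{multline*}
p(M/F)\Big(q^{-1}\beta(F)(1+y_F)-\gamma(F)\,y_F
+\sum_{H\subseteq F}\beta(H)\beta(H,F)\,y_H\Big)\\
+\beta(F)\sum_{G\supseteq F}\beta(F,G)\,p(M/G)\,(y_G-y_F).
\end{multline*}
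If $e\in F$, this equals
\[
p(M/F)\Big(\gamma(F)-\sum_{e\in H\subseteq F}\beta(H)\beta(H,F)\Big),
\]
which vanishes by taking the coefficient of $q$ in Lemma \ref{linear}(1) for
$M|F$. If $e\notin F$, it equals
\[
\beta(F)\Big(q^{-1}p(M/F)-\sum_{G\supseteq F+e}\beta(F,G)\,p(M/G)\Big),
\]
which vanishes by Lemma \ref{linear}(1) for $M/F$.
\end{proof}

\subsection{The induction}\label{induction}

A sum of two forms of index one can have index two. The next lemma gives a
condition that rules this out.

\begin{lemma}\label{sum}
Let $A$ and $B$ be quadratic forms of index at most one on a finite-dimensional
real vector space $V$. Suppose that $a,b\in V$ satisfy
\[
A(a,v)=B(b,v)\ \text{ for all }v\in V,\qquad A(a,a+b)>0.
\]
Then $A+B$ has index at most one.
\end{lemma}

\begin{proof}
The form $A\oplus B$ on $V\oplus V$ has index at most two, and its restriction
to the diagonal is $A+B$. The vector $(a,-b)$ is orthogonal to the diagonal, and
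its square is $A(a,a)+B(b,b)=A(a,a+b)>0$. A positive definite plane in the
diagonal would span, together with this vector, a positive definite subspace of
dimension three.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
We use induction on $|E|$, for all admissible $\phi$ at once. If $E$ is empty,
the form is $\phi(\tau^2)$ on a plane. Its determinant
$\phi(1)\phi(q^{-2})-\phi(q^{-1})^2$ is nonpositive, so its index is at most
one. If $M$ has a loop, the form is zero.

Now let $M$ be loopless, choose any $e\in E$, and take $\kappa$ as in Lemma
\ref{kernel}. For $v=(\tau,x)$, the vector $v+x_e\kappa$ has $e$-coordinate
zero. Lemmas \ref{kernel} and \ref{dc} give
\[
\phi\big(Q_M(v)\big)=\phi\big(Q_M(v+x_e\kappa)\big)
\le\phi\big(R((v+x_e\kappa)')\big).
\]
The linear map $v\mapsto(v+x_e\kappa)'$ therefore embeds any positive definite
subspace for $\phi\circ Q_M$ as a positive definite subspace for $\phi\circ R$.
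So it suffices to show that $\phi\circ R$ has index at most one.

If $e$ is a coloop, then $R=q\,Q_{M/e}$, and we apply the induction hypothesis
to $g\mapsto\phi(qg)$. If $M/e$ has a loop, then $R=Q_{M\setminus e}$, and the
induction hypothesis applies again. There remains the case in which $M/e$ is
loopless and $R=Q_{M\setminus e}+Q_{M/e}$. In $V_{E\setminus e}$, consider the
vectors
\[
\delta=(1,0),\qquad d=(q^{-1},-z).
\]
We claim that
\begin{equation}\label{key}
Q_{M\setminus e}(d,u)=Q_{M/e}(\delta-d,u)\qquad\text{for all }u\in V_{E\setminus e}.
\end{equation}

Given $u=(\tau,y)$, let $v=(\tau,x)\in V_E$ with $x_F=y_{F\setminus e}$. Then
$x_e=0$, $v'=u$, and $x_{S+e}=x_S$ for all $S\subseteq E\setminus e$. Let
$\eta\in V_E$ have $e$-coordinate $1$ and all other coordinates $0$. Then
$\kappa+\eta$ has $e$-coordinate zero, and $(\kappa+\eta)'=d$. Evaluate the
bilinear version of \eqref{Qdc} at $\kappa+\eta$ and $v$. The sum over $S$ drops
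out, since $x_{S+e}=x_S$. With Lemma \ref{kernel}, this gives
\[
R(d,u)=Q_M(\kappa+\eta,v)=Q_M(\eta,v).
\]
On the other hand, since $x_e=0$ and $\beta(\{e\})=1$, the definition of $Q_M$
gives
\[
Q_M(\eta,v)=\tau\,p(M/e)+\sum_{G\ni e}\beta(\{e\},G)\,p(M/G)\,x_G
=\tau\,p(M/e)+L_{M/e}(y)=Q_{M/e}(\delta,u).
\]
Thus $R(d,u)=Q_{M/e}(\delta,u)$, which is \eqref{key}.

Finally, $Q_{M\setminus e}(d,\delta)=\Delta(M,e)$, and
$\phi(\Delta(M,e))>0$ by Lemma \ref{linear}(2). By the induction hypothesis,
$A=\phi\circ Q_{M\setminus e}$ and $B=\phi\circ Q_{M/e}$ have index at most one.
Lemma \ref{sum}, with $a=d$ and $b=\delta-d$, shows that $\phi\circ R=A+B$ has
index at most one.
\end{proof}

This proves Theorem \ref{main}.

\medskip
The smallest matroid that needs the last step is the three-point line, with
$E=\{1,2,3\}$. There
\[
Q_M(\tau,x)=(q^2+q)\tau^2+2(q\tau+x_E)(x_1+x_2+x_3)+2\tau x_E+(q^{-1}-1)x_E^2.
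\]
For $e=3$ and $u=(\tau,y)$, both sides of \eqref{key} equal
$q\tau+y_{\{1,2\}}$, and $\Delta(M,e)=q$.

\end{document}
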